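\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}

\begin{document}

\title[Higher Chow cycles on holomorphic symplectic manifolds]{Higher Chow cycles and the Hodge-$\mathcal{D}$-conjecture for holomorphic symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective irreducible holomorphic symplectic manifold of dimension $2n\geq 4$ with $b_2\geq 5$, of any deformation type.
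We prove Beilinson's Hodge-$\mathcal{D}$-conjecture for $(2,1)$- and $(2n,1)$-cycles on $X$.
Hence $X$ carries non-torsion indecomposable $(p,1)$-cycles for all $2\leq p\leq 2n$ as soon as its Picard number is not maximal.
The cycles come from rigid polygons of rational curves on a Lagrangian fibration.
They are carried to all projective deformations by algebraic isometries, which we construct by extending a fiberwise Fourier--Mukai transform over the singular fibers.
\end{abstract}

\maketitle

\section{Introduction}

The higher Chow groups $\CH^p(X,1)$ of a smooth complex projective variety \cite{Bl} come with a real regulator map
\begin{equation*}
r\colon \CH^p(X,1)\otimes\R\to H^{p-1,p-1}(X,\R).
\end{equation*}
Decomposable cycles, those coming from $\CH^{p-1}(X)\otimes\C^{\times}$, account only for the span of the algebraic classes.
Beilinson's \textit{Hodge-$\mathcal{D}$-conjecture} \cite{Be} asks for $r$ to be surjective, and so asks for many indecomposable cycles.
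It is still expected over number fields.
Over $\C$ it fails for very general surfaces of high degree \cite{MSt}, but Chen and Lewis \cite{CL} proved it for general $K3$ and abelian surfaces.

Ma and Sato \cite{MS} proposed holomorphic symplectic manifolds as the natural source of higher Chow cycles in higher dimension.
They constructed indecomposable $(2,1)$- and $(4,1)$-cycles on the Fano varieties of very general cyclic cubic fourfolds, and pointed out that Collino's cycles \cite{Co} give further examples.
Both constructions depend on cubic equations and on a genericity assumption.
The purpose of this paper is to show that neither is needed.

\begin{theorem}\label{thm: main}
Let $X$ be a projective irreducible holomorphic symplectic manifold of dimension $2n\geq4$ with $b_2(X)\geq5$.
\begin{enumerate}
\item The real regulator is surjective on $\CH^2(X,1)\otimes\R$ and on $\CH^{2n}(X,1)\otimes\R$.
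\item For $2\leq p\leq 2n$, the group $\CH^p(X,1)_{\rm ind}$ has rank at least $b_2(X)-2-\rho(X)$.
\end{enumerate}
\end{theorem}

Here $\CH^p(X,1)_{\rm ind}$ is the quotient by the decomposable cycles, and $\rho(X)$ is the Picard number.
The theorem covers the four known deformation types and any other type with $b_2\geq5$.
It applies to every projective member, including those defined over number fields.
When $\rho(X)$ is maximal, (2) is empty, and we make no claim about indecomposable cycles in that case.

The proof takes place on a deformation of $X$ with two Lagrangian fibrations over $\proj^n$.
Here we rely on recent preprints which prove the SYZ conjecture \cite{EM}, \cite{OA1}, identify the base \cite{OA2}, and exclude multiple fibers in codimension one \cite{KOS}, \cite{KV}.
There are three steps.
\begin{enumerate}
\item Extend a fiberwise Fourier--Mukai transform over all singular fibers (\S\ref{sec: FM}, \S\ref{sec: extension}).
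\item Deduce that the Beauville--Bogomolov duality $H^{4n-2}\simeq H^2$ and a dense group of rational isometries are algebraic (\S\ref{sec: isometry}).
\item Construct one family of $(2n,1)$-cycles with nonzero primitive regulator, over an open set of a polarized period domain (\S\ref{sec: polygon}).
\end{enumerate}
The duality in (2) takes over the role of the Fano correspondence in \cite{MS}.
The isometries move the cycles of (3) to every point of the period domain, and turn their regulators in every direction.

For $K3^{[n]}$ type, step (2) is due to Markman \cite{Ma2}, after Buskin \cite{Bu} for $K3$ surfaces, and we use their deformation method.
The idea of composing the transforms of two transverse fibrations is due to Kapustka and Kapustka \cite{KK}.
Hartlieb and Shah \cite{HS}, building on Bottini \cite{Bo}, carried it out for $K3^{[n]}$ and OG10 type.
There the fibers are compactified Jacobians or Prym varieties, and Poincar\'e sheaves are available.
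In general the fibers over points of codimension $\geq2$ are unknown, and step (1) has to do without them.
We twist a semi-homogeneous bundle by a Brauer class which is wildly ramified at an ordinary prime.
Its endomorphism algebra then degenerates to the Frobenius direct image of the structure sheaf, which is locally free everywhere.
This was suggested by the quantizations of Bezrukavnikov and Kaledin \cite{BeK}.

The idea of step (3) is as follows.
Let $g$ be an automorphism which translates the fibers of a Lagrangian fibration.
If a rational curve $\ell$ meets two fibers that $g$ fixes pointwise, then all the curves $g^j\ell$ pass through the same two points, and we can form closed polygons from them.
Suitable polygons are rigid, so they survive in every deformation that keeps their class algebraic.
Repeating curves in a chain in order to adjust the class is a device from \cite{BHT}.
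As in \cite{CL}, the regulator is detected by its logarithmic growth under degeneration.

In \S\ref{sec: prelim} we fix notation and state the results we quote.
The three steps occupy \S\ref{sec: FM}--\S\ref{sec: polygon}, and Theorem \ref{thm: main} is proved in \S\ref{sec: proof}.

\section{Preliminaries}\label{sec: prelim}

In this section we collect the background and choose the manifold on which we work.

\subsection{Holomorphic symplectic manifolds}

Fix a deformation type with $n\geq2$ and $b_2\geq5$.
Let $\Lambda$ be its Beauville--Bogomolov lattice and $\mathfrak{M}$ a component of the marked moduli space.
We write $\sigma$ for the symplectic form and $\mathsf{b}\colon H^2\to H^{4n-2}$ for the rational isomorphism given by the bilinear form.
We use the following facts.

\begin{itemize}
\item[(S1)] The period map on $\mathfrak M$ is surjective, and manifolds with the same period are bimeromorphic.
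The monodromy group ${\rm Mon}$ has finite index in ${\rm O}(\Lambda)$.
A parallel transport Hodge isometry between projective manifolds is algebraic, and comes from an isomorphism if it preserves the K\"ahler cones (see \cite{Ma1}).
\item[(S2)] The K\"ahler cone is cut out of the positive cone by walls $\delta^{\perp}$, with $\delta\in{\rm NS}$ and $-C\leq(\delta,\delta)<0$. Here $C$ depends only on the deformation type \cite{AV}.
\item[(S3)] A nonzero nef isotropic class defines a Lagrangian fibration $f$ \cite{EM}, \cite{OA1}. Its base is $\proj^n$ \cite{OA2}, and it has no multiple fibers in codimension one \cite{KOS}, \cite{KV}.
\item[(S4)] All fibers of $f$ are Lagrangian, $R^if_*\OO\simeq\Omega^i_{\proj^n}$, and the restriction of $H^2$ to a smooth fiber has rank one \cite{Mat}.
\end{itemize}

Let $\Gamma$ be the image of ${\rm Spin}(\Lambda_\Q)$ in ${\rm SO}(\Lambda_\Q)$.
By classical results on quadratic forms, $\Gamma$ is transitive on the vectors of a given nonzero square.
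It is generated by the rational Eichler transvections along any two non-orthogonal isotropic vectors.

\subsection{Higher Chow cycles and regulators}

A $(2n,1)$-cycle on a $2n$-fold is represented by a sum $\xi=\sum(C_i,\phi_i)$ of curves with rational functions, with $\sum{\rm div}(\phi_i)=0$.
Up to a constant, its real regulator is the functional
\begin{equation}\label{eqn: regulator}
\eta\mapsto\sum_i\int_{C_i}\log|\phi_i|\,\eta
\end{equation}
on $H^{1,1}(X,\R)$.
The regulator commutes with algebraic correspondences.

\subsection{A manifold with two fibrations}\label{ssec: X}

Take isotropic $e,e'\in\Lambda$ with $(e,e')\ne0$.
For a large prime $l$, take $u\perp e,e'$ such that $u\notin l\Lambda$ and $(u,u)$ is a nonzero multiple of $l$.
The vectors $e$ and $2(e,e')(e+u)-(u,u)e'$ are isotropic and independent modulo $l$, and their product is a nonzero multiple of $l$.
So the saturation $N$ of their span has signature $(1,1)$, and all its squares are divisible by $l$.

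Until \S\ref{sec: proof}, $X\in\mathfrak M$ denotes a very general manifold with ${\rm NS}(X)=N$.
Since $\rk N^\perp\geq3$,
\begin{equation}\label{eqn: generic}
\text{$\sigma$ lies in no proper subspace of $N^{\perp}_{\C}$ defined over $\bar{\Q}$.}
\end{equation}
By (S2) the K\"ahler cone is the whole positive cone.
By (S3) we get Lagrangian fibrations $f,f'\colon X\to B=\proj^n$, with $(f,f')$ finite.
Put $H=f^*\OO(1)$ and $L=f'^*\OO(1)$.
We write $X_V=f^{-1}(V)$.

Let $v$ be a holomorphic $1$-form on a Stein open set $V\subset B$.
The vertical vector field dual to $f^*v$ has a time-one flow $t_v$.
Its contraction with $c_1(L)$ lies in $H^1(X_V,\OO)$ and exponentiates to a line bundle $P_v$.
By (S4), every topologically trivial line bundle on $X_V$ has this form.
We have
\begin{equation*}
t_v^*L\simeq L\otimes P_v,\qquad t_v^*P_u\simeq P_u,
\end{equation*}
because this holds on the smooth fibers and $R^1f_*\OO$ is torsion-free.

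\section{A Fourier--Mukai transform in codimension one}\label{sec: FM}

In this section we construct the transform outside a subset of codimension two in $B$, and study the vector bundles it produces.

\subsection{The kernel}

The generic fiber $X_\eta$ is a torsor under an abelian variety $J$.
Let $\delta\colon X_\eta\times X_\eta\to J$ be the difference map.
For every sufficiently divisible $c\geq3$ there is a symmetric ample line bundle $\mathcal L$ on $\hat J$ with $\phi_{\mathcal L}\circ\phi_L=c$.
We take $c$ to be good for $f'$ as well.
The Fourier--Mukai transform $\hat{\mathcal L}$ is a slope-stable, projectively flat bundle on $J$ with $c_1/\rk=-L/c$ and $\chi=(-1)^n$.
Put $K_\eta=\delta^*\hat{\mathcal L}$.

On a smooth fiber this kernel is conjugate to $\otimes\mathcal L$ under Mukai's equivalence \cite{Mu}.
So it is an equivalence, and it acts on Chern characters by
\begin{equation}\label{eqn: SL2}
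q^ne^{aL/q}\mapsto(-1)^n(q-ca)^ne^{aL/(q-ca)}.
\end{equation}

\begin{proposition}\label{prop: codim1}
Over an open set $U\subset B$ with complement of codimension $\geq2$, the sheaf $K_\eta$ extends to a maximal Cohen--Macaulay sheaf $K$ on $X_U\times_UX_U$.
Its integral functor $\Phi$ is fully faithful over every open subset of $U$.
\end{proposition}

\begin{proof}
We freely remove subsets of codimension $\geq2$ from $U$.
By Sard's theorem we may assume $\rk df\geq n-1$ on $X_U$.

Regard the bundles $K_\eta|_{\{x\}\times X_\eta}$ as sheaves on $X$, and let $M$ be their closure in the Simpson moduli space.
As $\chi=\pm1$, this moduli space is fine and consists of stable sheaves.
Let $K$ be the universal sheaf.
Each $K_y$ is simple, so it is a sheaf on a scheme-theoretic fiber of $f$.
This defines $M\to B$, and $M$ is birational to $X$ over $B$.
The operations $t_v^*$ and $\otimes P_v$ preserve stability.
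By continuity they preserve $M$, and $t_v^*K_y\simeq K_y\otimes P_{-v/c}$.

Let $b\in U$ and $y,y'\in M_b$.
Following \cite{AF}, we show that
\begin{equation}\label{eqn: jump}
\dim\{v\in T^*_bB\mid \Ext^*(K_y,K_{y'}\otimes P_v)\ne0\}\leq1.
\end{equation}
For such $v$ we have $H^i(X_b,F\otimes P_v)\ne0$, for some $i$ and some $F=\E xt^j(K_y,K_{y'})$.
Let $G$ be the Zariski closure of the flows in ${\rm Aut}(X_b)$, and $Z$ a closed orbit.
Then $Z$ is an abelian variety, and $T_b^*B\to Z$ has fibers of dimension $\leq1$.
Both $F$ and $P_v$ are $G$-invariant.
Let $G_F$ be the identity component of the group of pairs $(t\in G,\ t^*F\simeq F)$.
The $\mathbb G_m$-extension of $G_F$ defined by $P_v$ acts on $H^i(F\otimes P_v)$ with weight one.
Taking the determinant, we see that a power of $P_v|_Z$ becomes trivial on $G_F$.
Only countably many line bundles on $Z$ become trivial there, since they come from characters of the stabilizer.
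As $L|_Z$ is ample, \eqref{eqn: jump} follows.

We may assume that $M_U\to U$ has $n$-dimensional fibers.
Apply \eqref{eqn: jump} to the map $T_b^*B\times M_b^2\to M_b^2$ which twists the second sheaf.
It shows that the pairs in $M_b^2$ with $\Ext^*(K_y,K_{y'})\ne0$ form a set of dimension $\leq n+1$.
For general $b$ this set is the diagonal.
So the relative Ext complex $Q$ on $M_U\times M_U$ has support of dimension $\leq2n$.

We now argue as in \cite[\S5, \S6]{BKR}.
Off the diagonal, $Q$ has amplitude $[1,2n-1]$ by stability and Serre duality, so it vanishes there by the intersection theorem.
The top cohomology of $Q|_{M_U\times\{y\}}$ is $\C(y)$.
By \cite[Corollary 5.3]{BKR}, $M_U$ is smooth and $Q\simeq\OO_\Delta[-2n]$.
Thus the functor is fully faithful.
Comparing $Q^\vee\simeq\Delta_*\omega_{M_U}^{-1}$ with Serre duality on $X$ gives $\omega_{M_U}\simeq\OO$.
Hence $M_U\dashrightarrow X_U$ is an isomorphism in codimension one.
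It is an isomorphism, because $X_U/U$ has Picard number one.
We twist $K$ by a line bundle so that it extends $K_\eta$.

Finally, $K_y$ is pure, so its non-Cohen--Macaulay locus has dimension $\leq n-2$.
This locus is invariant under the flows, hence empty.
\end{proof}

\subsection{Standard bundles}

We call a vector bundle $E$ on $X_U$ \textit{standard} if it is a shift of $\Psi(\OO)$, where $\Psi$ is a composition of the functors $\Phi$ and $\otimes L^{\pm1}$.
On a smooth fiber, ${\rm ch}(E)=q^ne^{aL/q}$ with $q>0$, $\gcd(a,q)=1$ and $q\equiv\pm1\bmod c$.
We call $a/q$ the \textit{slope} and $q$ the \textit{denominator}.
For $k\gg0$, $\Phi(L^k)$ and $\Phi(L^{-k})[n]$ are standard, with denominators $ck-1$ and $ck+1$.
By full faithfulness the traceless endomorphisms satisfy
\begin{equation}\label{eqn: acyclic}
Rf_*\sEnd_0(E)=0.
\end{equation}

\begin{lemma}\label{lem: standard}
Let $E$ be standard with denominator $q$.
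\begin{enumerate}
\item If $P_v^{\,q}$ is trivial, then $E\otimes P_v\simeq E$ locally over $U$.
\item If $C\subset U$ is a general line and $D\in\Z H+\Z L$, then
\begin{equation*}
\chi(X_C,\sEnd(E)(D))=\int_Xe^{qD}(1-e^{-qH})^{n-1}{\rm td}_X.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eqn: acyclic} the flows lift to $\proj(E)$.
Taking determinants along a flow gives $t_u^*E\simeq E\otimes P_{au/q}$.
If $P_{qv}$ is trivial, then $t_{cqv}$ is the identity, as one sees on smooth fibers.
So $E\simeq E\otimes P_v^{\,ac}$, and $ac$ is prime to $q$.

(2) Write $W=X_C$.
At each of the finitely many critical values in $C$, the only covectors whose vector fields have a zero are conormal to the discriminant.
Choose a subbundle of rank $n-1$ of $\Omega^1_B|_C$ avoiding these conormal lines.
Its pullback is a regular foliation $\mathcal F\subset T_W$ of codimension two.

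Absorb the shift into $\Psi$ and put $E_k=\Psi(L^k)|_W$.
If $\rk E_k\ne0$, then \eqref{eqn: acyclic} holds for $E_k$.
So its traceless Atiyah class vanishes along $\mathcal F$, and comes from the conormal bundle of $\mathcal F$.
The Atiyah classes of $H$ and of $T_W/\mathcal F$ have the same property, the latter by Bott's connection.
The conormal bundle has rank two.
Hence every polynomial of degree $\geq3$ in $H$, the Chern classes of $X$, and the components of the classes ${\rm ch}(E_k)e^{-c_1/\rk}$ vanishes on $W$.

With $\tau=c_2(X)/12$ we can therefore write
\begin{equation*}
{\rm td}_W=1-\tfrac{n-1}{2}H+\tau,\qquad
{\rm ch}(E_k)=q_k^n\,e^{\mu_kL+\nu_kH}(1+\kappa_k),\quad\kappa_k\in H^4(W).
\end{equation*}
All terms are rational functions of $k$, regular at $0$.
By \eqref{eqn: SL2}, $q_0=q$ and $\mu_k-\mu_0=k/(qq_k)$.
Compare the coefficients of $k^{n-1}$ in the expansion of $\chi(E_0,E_k)=\chi(W,L^k)$ at $k=0$.
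This gives
\begin{equation*}
q^2\int_W(2\kappa_0+\tau)L^{n-1}=\int_W\tau L^{n-1}.
\end{equation*}
Since ${\rm ch}(\sEnd E)=q^{2n}(1+2\kappa_0)$, both sides of (2) equal
\begin{equation*}
q^{2n}\int_W\Bigl(\frac{D^{n+1}}{(n+1)!}-\frac{n-1}{2}\frac{D^nH}{n!}\Bigr)+q^{2n-2}\int_W\frac{D^{n-1}\tau}{(n-1)!}.\qedhere
\end{equation*}
\end{proof}

\section{Extension over all fibers}\label{sec: extension}

A bar will denote the direct image of a sheaf from the part over $U$ to the whole space.
This section proves the following.

\begin{theorem}\label{thm: FM}
The sheaf $\bar K$ on $X\times_BX$ is maximal Cohen--Macaulay, and is the kernel of an autoequivalence of $D^b(X)$.
\end{theorem}

We deduce it in \S\ref{ssec: FM proof} from the next statement, which we prove by reduction modulo $p$.

\begin{proposition}\label{prop: bundles}
Let $p$ be a sufficiently large prime.
If $E$ is standard with denominator $p$, then $\bar E$ is locally free.
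If $E_1,E_2$ are two such bundles and $E_1$ has the smaller slope, then $Rf_*\sHom(\bar E_1,\bar E_2)$ is a vector bundle in degree $0$.
\end{proposition}

\subsection{A ramified Brauer class}

We view $(X,f,f')$ as the geometric generic fiber of a family over a scheme smooth over $\Z$, with submersive period map to the period domain of $N^\perp$.
After shrinking, the Hodge cohomology is locally free, the Hodge spectral sequence degenerates, and $\sigma$ is nondegenerate in all fibers.
We may also assume that $(f,f')$ is finite and that $R^if_*\OO\simeq\Omega^i$ in all fibers.

Put $\mathbf k=\bar{\mathbb F}_p$.
Any $\mathbf k$-point of the base lifts to a $W(\mathbf k)$-point through the generic point.
This gives a model $\X$ over $W(\mathbf k)$, whose geometric generic fiber we identify with $X$.
Bloch and Kato \cite{BK} define a \textit{residue}
\begin{equation*}
H^2(X,\mu_p^{\otimes2})\to H^0(\X_{\mathbf k},\Omega^2_{\log}),
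\end{equation*}
given locally by $\{a,b\}\mapsto d\log a\wedge d\log b$ for units $a,b$.

\begin{lemma}\label{lem: ordinary}
For large $p$ we can choose $\X$ so that some $w\in N^\perp/p$ has nonzero residue.
\end{lemma}

\begin{proof}
First, the Hasse invariant is not identically zero on the family modulo $p$.
Let $\mathcal N\subset H^2_{\rm dR}$ be the first step of the conjugate filtration, a horizontal line bundle.
Consider $\mathcal N^\perp$ for the pairing $\int xy(H+L)^{2n-2}$, which is perfect for large $p$.
It contains $H$ and $L$, because the conjugate filtration is multiplicative.
If the Hasse invariant vanished, $\mathcal N^\perp$ would also contain $\sigma$ and its derivatives.
Together these classes span $H^2_{\rm dR}$, a contradiction.

Choose $\X_{\mathbf k}$ with nonzero Hasse invariant, so that the slopes on $H^2$ are $0,1,\dots,1,2$.
We claim that it is ordinary in all degrees.
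The Looijenga--Lunts--Verbitsky action of $\mathfrak{so}(H^2)$ on cohomology is determined by the ring structure, so Frobenius normalizes it.
Let $\nu$ act by $s-k/2$ on the part of slope $s$ in $H^k$.
Then $\nu=\nu_0+\nu_1$, where $\nu_0\in\mathfrak{so}(H^2)$, $\nu_1$ centralizes $\mathfrak{so}(H^2)$, and both commute with Frobenius.
The operator acting by $(i-j)/2$ on $H^{i,j}$ also lies in $\mathfrak{so}(H^2)_\C$.
It is conjugate to $\nu_0$, as we see on $H^2$.

The $\lambda$-eigenspace of $\nu_1$ in $H^k$ is a sub-isocrystal with mean Hodge weight $k/2$ and mean slope $k/2+\lambda$.
Weak admissibility gives $\lambda\geq0$, and the trace of $\nu_1$ is zero.
So $\nu_1=0$.
The Newton and Hodge polygons agree, and $\X_{\mathbf k}$ is ordinary by \cite[Proposition 7.3]{BK}.

By \cite[Theorem 8.1]{BK}, the nearby cycle spectral sequence for $H^*(X,\Z/p)$ now has terms $H^i(\X_{\mathbf k},\Omega^j_{\log})(-j)$.
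For $p\geq5$ inertia acts on the rows $j=0,1,2$ by distinct characters.
So the residue map is onto $H^0(\Omega^2_{\log})\ne0$.
It kills $N/p$, and $H^2(X,\Z/p)=N/p\oplus N^\perp/p$ for large $p$.
\end{proof}

We replace $W(\mathbf k)$ by a finite extension whenever necessary, and write $\pi$ for a uniformizer.
Let $R$ be the strict henselization of $\X$ at the generic point of $\X_{\mathbf k}$, and $F$ its residue field.

\begin{lemma}\label{lem: symbol}
Over $R[1/p]$, the Brauer class of $w$ is that of a division algebra of degree $p^n$ whose maximal order reduces modulo $\pi$ to $F^{1/p}$.
\end{lemma}

\begin{proof}
The residue of $w$ is a nonzero multiple of $\sigma$, hence nondegenerate.
We first write it as $\sum_{i=1}^nd\log x_i\wedge d\log y_i$ in the complete local ring of a closed point.
Choose units $x_i,y_i$ for which this holds at the origin.
The error is closed and fixed by the Cartier operator.
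Its lowest homogeneous term is therefore killed by that operator, hence exact, and we remove it by changing $x_i,y_i$ in degree $\geq2$.
Repeating this gives a formal solution.
The equation is polynomial over the subring of $p$-th powers.
By Artin approximation it has a solution \'etale locally, and so in $F$.
The $x_i,y_i$ form a $p$-basis of $F$.

By \cite[Theorem 1.4]{BK}, the kernel of the residue on $H^2(R[1/p],\mu_p^{\otimes2})$ has a finite filtration with the following quotients.
They are generated by symbols $\{\,\cdot\,,\pi\}$, and by symbols $\{1+\pi^mz,y\}$ which depend additively on $z\,d\log y\in\Omega^1_F$.
The $d\log x_i$ and $d\log y_i$ form a basis of $\Omega_F^1$.
So successive corrections of lifts $a_i,b_i$ of $x_i,y_i$ give $w=\sum_i\{a_i,b_i\}+\{u,\pi\}$.
Adjoining $\pi^{1/p}$ kills the last term.
The tensor product of the symbol algebras $(a_i,b_i)$ over $R$ reduces to the field $F^{1/p}$, so it is the maximal order of a division algebra.
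\end{proof}

\subsection{Orders}

By (S4) and the irreducibility of the Hodge structure $N^\perp_\Q$, classes in $N^\perp$ restrict to torsion classes on all fibers of $f$.
For large $p$ the stalks of $R^2f_*\Z$ have no $p$-torsion.
So the $\mu_p$-gerbe $w$ is trivial \'etale locally on $B$.
Locally over $B$ there is then a $w$-twisted line bundle $\mathcal P$ with $\mathcal P^p\simeq\OO$, unique up to a $p$-torsion bundle $P_v$.

Let $E$ be standard with denominator $p$.
By Lemma \ref{lem: standard}(1) and reflexivity, the sheaves $\bar E\otimes\mathcal P$ are locally isomorphic over $B$.
Their automorphisms are units on $B$.
As ${\rm Br}(\proj^n)=0$, they glue to a reflexive $w$-twisted sheaf $\tilde E$.

Lemma \ref{lem: standard}(2) also holds for $\sEnd(\tilde E)$.
Indeed, this sheaf is obtained by regluing $\sEnd(E)$ with automorphisms of order dividing $p$.
Such a regluing does not change the degree of $f_*(\sEnd(E)(D))$ on $C$.

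Let $\A$ be the reflexive algebra on $\X$ which extends $\sEnd(\tilde E)$ and is the maximal order of Lemma \ref{lem: symbol} at the generic point of $\X_{\mathbf k}$.
Let $Y$ and $B_1$ be the spaces $\X_{\mathbf k}$ and $\proj^n_{\mathbf k}$ with structure sheaves $\OO^{1/p}$.
Abstractly $Y\to B_1$ is again the special fibration, and we still call it $f$.
The algebra $\A/\pi$ is finite and torsion-free, so
\begin{equation*}
\A/\pi\subset\OO_Y.
\end{equation*}
The right side of Lemma \ref{lem: standard}(2), with $q=p$, is the Euler characteristic of $\OO_Y\otimes\OO_{\X_{\mathbf k}}(D)$ over a general line.
So the quotient $\OO_Y/(\A/\pi)$ has Hilbert polynomial zero over a general line.
Hence
\begin{equation}\label{eqn: codim1 equality}
\A/\pi=\OO_Y\ \text{ over an open set $U_1\subset B_1$ with complement of codimension $\geq2$.}
\end{equation}

We need two remarks on a reflexive sheaf $M$ on $\X$.
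If $z$ has codimension $\geq2$ in $Y$, then $H^2_z(M)$ has finite length, by Grothendieck's finiteness theorem.
Moreover,
\begin{equation}\label{eqn: codim3}
\begin{gathered}
\text{if $M/\pi$ agrees with a locally free sheaf outside codimension $3$,}\\
\text{then $M/\pi$ is locally free.}
\end{gathered}
\end{equation}
Indeed, at a generic point $z$ of the bad locus we would have $H^2_z(M/\pi)=0$.
Then $H^2_z(M)=0$ by Nakayama's lemma, and so $H^1_z(M/\pi)=0$.

\begin{lemma}\label{lem: bimodule}
Let $E,E'$ be standard with denominator $p$, each for $f$ or for $f'$, with orders $\A,\A'$.
Let $I$ be a reflexive $(\A,\A')$-bimodule extending $\sHom(\tilde E',\tilde E)$.
On any open set of $Y$ where $\A/\pi=\A'/\pi=\OO_Y$, the sheaf $I/\pi$ is a line bundle on $Y$.
\end{lemma}

\begin{proof}
The sheaf $I/\pi$ is torsion-free of rank one on $Y$.
By \eqref{eqn: codim3} we may localize at a point of codimension two in $Y$.
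Then $I$ has projective dimension $\leq1$ over the local ring $\A'$, and $I[1/\pi]$ is projective.
The map $\A={\rm End}_{\A'}(I)\to{\rm End}(I/\pi)=\OO_Y$ is onto.
So $\pi$ is injective on the $\pi$-power torsion module $\Ext^1_{\A'}(I,I)$, which therefore vanishes.
A minimal resolution shows that $I$ is free.
\end{proof}

\subsection{Proof of Proposition \ref{prop: bundles}}

The main point is the following.

\begin{lemma}\label{lem: purity}
We have $\A/\pi=\OO_Y$ everywhere.
\end{lemma}

\begin{proof}
Put $\A_r=\A/\pi^r$.
Since $f_*\A$ has rank one, there is a largest $m$ such that $f_*\A_m\to\OO_{B_1}$ is onto over $U_1$.
The obstruction to lifting a section of $f_*\A_m$ one step further vanishes on $\pi f_*\A_m$.
It is thus a nonzero derivation $\OO_{U_1}\to R^1f_*\OO_Y=\Omega^1_{U_1}$.
As $\Omega^1_{\proj^n}$ is simple,
\begin{equation}\label{eqn: derivation}
\text{this obstruction is $\gamma\mapsto a\,d\gamma$ for some $a\in\mathbf k^\times$.}
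\end{equation}

By \eqref{eqn: codim3} it suffices to treat the generic points of the fiber over a point $s\in B_1$ of codimension two.
Let $V={\rm Spec}\,\OO_{B_1,s}$.
Cover $V^*=V-\{s\}$ by two affine sets $V_1,V_2$, with intersection $V_{12}$.

We use the second fibration to obtain a good model at these points.
Take a standard bundle for $f'$ with denominator $p$, its order $\A'$, and a bimodule $I$ as in Lemma \ref{lem: bimodule}.
Let $U_1'$ be its open set from \eqref{eqn: codim1 equality}.
Put
\begin{equation*}
Y^*=Y_{V^*},\qquad Y'=Y_V\cap f'^{-1}(U_1'),\qquad Y^\circ=Y^*\cup Y'.
\end{equation*}
Since $(f,f')$ is finite, $Y_V-Y^\circ$ has codimension $\geq4$.
So $H^i(Y^\circ,\OO)=\Omega^i(V)$ for $i\leq2$, and
\begin{equation}\label{eqn: split}
H^i(Y^*,\OO)=H^i(Y^\circ,\OO)\oplus H^1(V^*,\Omega^{i-1}),\qquad i=1,2.
\end{equation}

For a section $u\equiv1\bmod\pi$ of $\A_r$ over $Y_{V_{12}}$, let $M(u)$ be the invertible right $\A_r$-module on $Y^*$ with transition function $u$.
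Call $u$ \textit{extendable} if $M(u)\otimes I$ extends from $Y^*\cap Y'$ to an invertible $\A'_r$-module on $Y'$.
This is automatic for $r=1$.
Lifting $M(u)$ together with such an extension is controlled by $H^1(Y^\circ,\OO)$ and $H^2(Y^\circ,\OO)$.
So \eqref{eqn: split} has two consequences.
\begin{itemize}
\item[(a)] If $u$ is defined modulo $\pi^{r+1}$ and extendable modulo $\pi^r$, then $u(1+\pi^r\gamma)$ is extendable for some $\gamma\in\OO(V_{12})$.
This property depends only on the class of $\gamma$ in $H^1(V^*,\OO)$.
\item[(b)] If $u$ is extendable modulo $\pi^r$, then $M(u)$ lifts to $\A_{r+1}$.
Indeed the obstruction vanishes over $V_1$ and $V_2$, so it lies in both summands of $H^2(Y^*,\OO)$.
\end{itemize}

We claim that for every $r$ there is an extendable $u$ which is \textit{central}, meaning that it is a function on the base $\proj^n$ of $\X$.
Suppose this holds for $r$, and lift $u$ to a central function to all orders.
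Functions on $V_{12}$ lift to $\A_m$.
Applying (a) $m$ times, we find a section $\tilde\gamma$ of $\A_m$ such that $u(1+\pi^r\tilde\gamma)$ is extendable modulo $\pi^{r+m}$.
Let $\gamma$ be its reduction.
By (b) and \eqref{eqn: derivation}, $d\gamma=0$ in $H^1(V^*,\Omega^1)$.

By Cartier's theorem, $d\colon\OO_V/\OO_V^p\to\Omega^1_V$ is a split injection of $\OO_V^p$-modules.
So the class of $\gamma$ comes from $H^1(V^*,\OO^p)$.
Now $\OO_{B_1}^p$ is the structure sheaf of $\proj^n_{\mathbf k}$.
Hence we may take $\gamma$ central in (a), and the claim follows for $r+1$.

For central $u$ we have $\sEnd(M(u))=\A_r$.
Thus $\A_r|_{Y^*}$ extends to a flat deformation of $\OO_Y$ on $Y^\circ$.
Let $z$ be a generic point of $Y_s$; it lies in $Y^\circ$.
Every element of $\OO_{Y,z}$ then lifts to $\A_r$ on the punctured spectrum of $z$, for all $r$.
Its boundary in $H^2_z(\A)$ is therefore divisible by every power of $\pi$, hence zero.
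So the element lifts to $\A_z$.
\end{proof}

By Lemma \ref{lem: purity}, $\A$ is locally free, hence so is $\sEnd(\bar E)$.
By the theorem of Auslander and Goldman, the reflexive sheaf $\bar E$ is locally free.

For the second assertion, let $I$ extend $\sHom(\tilde E_1,\tilde E_2)$.
By Lemma \ref{lem: bimodule}, $I/\pi$ is a line bundle on $Y$.
Its norm to $\X_{\mathbf k}$ is numerically $\det I$, because $\det\A$ is numerically trivial.
So it is $f$-ample, by the assumption on the slopes.
Kodaira vanishing \cite{DI}, applied after twisting by large powers of $H$, gives $R^if_*(I/\pi)=0$ for $i>0$.
Hence $Rf_*I$ is a vector bundle in degree $0$.
\'Etale locally on $B$, the generic fiber of $I$ is $\sHom(\bar E_1,\bar E_2)$.
This proves Proposition \ref{prop: bundles}. \qed

\subsection{Proof of Theorem \ref{thm: FM}}\label{ssec: FM proof}

We now write $\Phi$ for the functor with kernel $\bar K$.
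Put $s=2n+1$ and fix large primes $q_1<\dots<q_{2s}$, all $\equiv-1\bmod c$.
Let $G_i^0$ be the extension of the standard bundle $\Phi(L^{(q_i+1)/c})|_{X_U}$.
It is locally free by Proposition \ref{prop: bundles}.

Let $p$ tend to infinity through primes with $p\equiv1\bmod c$ and $p\equiv-1\bmod q_i$ for all $i$.
Put
\begin{equation*}
G_i=G_i^0\otimes L^{k_i},\quad k_i=\frac{p+1+2q_i}{cq_i},\qquad G_\infty=L^{-(p-1)/c}.
\end{equation*}
The $k_i$ and the gaps $k_i-k_{i+1}$ tend to infinity.
By Serre vanishing and \eqref{eqn: SL2}, $\Phi(G_i)=\bar E_i$, where $E_i$ is standard with denominator $p$ and slope $-(p+q_i)/cp$.
Likewise $E_\infty=\Phi(G_\infty)[n]|_{X_U}$ is standard with denominator $p$ and slope $-(p-1)/cp$.

Over an affine set $V\subset B$, any $s$ consecutive $G_i$ generate $D^b(X_V)$ as a thick subcategory.
To see this, resolve the kernel of $(G_i^0)^\vee\boxtimes G_i^0\to\OO_\Delta$ on $X_V\times_VX_V$ by sums of bundles $L^{-a}\boxtimes L^{-a}$.
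This shows that a sufficiently regular bundle is generated by $G_i^0$, and that the kernel of the evaluation map has regularity bounded independently of the bundle.
As the gaps are large, each $L^k$ with $k\gg0$ has a resolution whose first $s$ terms are summands of sums of the chosen $G_i$.
Since $\Ext^s=0$, $L^k$ is a summand of the truncated resolution.
These $L^k$ generate.

For $j\leq s<i$, consider
\begin{equation*}
Rf_*\sHom(G_i,G_j)\to Rf_*\sHom(\bar E_i,\bar E_j).
\end{equation*}
Both sides are vector bundles in degree $0$, by Serre vanishing and Proposition \ref{prop: bundles}.
The map is an isomorphism over $U$, hence everywhere.
So $\Phi$ is fully faithful.
It is an equivalence because $\omega_X$ is trivial.

There is a natural map $\Phi(G_\infty)[n]\to\bar E_\infty$.
Applying $Rf_*R\sHom(\bar E_i,-)$ again gives a map of vector bundles which is an isomorphism over $U$.
The $\bar E_i$ generate, so $\Phi(G_\infty)[n]\simeq\bar E_\infty$.
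Thus $\Phi(L^{-k})[n]$ is a vector bundle for arbitrarily large $k$.
By duality and Serre vanishing, the derived dual of $\bar K$ has a single cohomology sheaf.
So $\bar K$ is Cohen--Macaulay. \qed

\section{Algebraic isometries}\label{sec: isometry}

In this section we compose the transforms of $f$ and $f'$, as in \cite{KK} and \cite{HS}, and deform the result.

\begin{theorem}\label{thm: isometry}
Let $X_1,X_2\in\mathfrak M$ be projective.
Then $\mathsf b$ and $\mathsf b^{-1}$ are induced by algebraic cycles on $X_1\times X_1$.
If $\gamma\in\Gamma$ sends the period of $X_1$ to that of $X_2$, then $\gamma\colon H^2(X_1,\Q)\to H^2(X_2,\Q)$ is algebraic.
\end{theorem}

Let $K,K'$ be the kernels of Theorem \ref{thm: FM} for $(f,c)$ and $(f',c')$, with functors $\Phi,\Phi'$.
They are flat over both factors, with Cohen--Macaulay fibers.
Fibers of $f$ and $f'$ meet in finite sets.
So the kernel $\E$ of $\Phi'\circ\Phi$ is a vector bundle on $X\times X$.

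Let $A$ be a general fiber of $f$.
For a $K$-theory class $\zeta$ of rank zero on $A$, restriction over a general line gives
\begin{equation}\label{eqn: c1}
c_1(\Phi'\zeta)=\rk(K')\,f'^*f'_*c_1(\zeta).
\end{equation}

\begin{lemma}\label{lem: stable}
For general $x$, the bundle $\E|_{\{x\}\times X}$ is slope-stable for the K\"ahler classes whose projection to $N_\R$ is close to the ray of $L$.
The same holds for $\E|_{X\times\{x\}}$ and $H$.
\end{lemma}

\begin{proof}
We argue as in \cite{Bo}.
The first bundle is $\Phi'(K_x)$, where $K_x$ is a stable bundle on $A$.
Let $\mathcal G$ be a proper saturated subsheaf.
Write $\alpha H+\beta L$ for its $c_1/\rk$ minus that of $\Phi'(K_x)$.
Then $\alpha,\beta$ have bounded denominators, and $\alpha+\beta$ is bounded above.

On the geometric generic fiber $A'$ of $f'$, our bundle is $\bigoplus_{y\in A\cap A'}K'_y\otimes K_x|_y$.
The $K'_y$ are stable of equal slope and pairwise non-isomorphic.
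So $\alpha\leq0$.
If $\alpha=0$, then $\mathcal G$ agrees in codimension one with $\Phi'(\mathcal G_0)$ for a proper saturated $\mathcal G_0\subset K_x$.
In that case $\beta<0$, by \eqref{eqn: c1} and the stability of $K_x$.
In both cases $\alpha H+\beta L$ is negative on $H+tL$ for $t$ larger than a fixed bound.
The second assertion is symmetric.
\end{proof}

Put $\kappa(\E)={\rm ch}(\E)e^{-c_1/\rk}$.
By \cite{Ta} and \cite[Lemma 4.1]{Ma2}, the correspondence $\kappa(\E)\sqrt{\rm td}$ is an isomorphism which reverses the degree and normalizes the action of $\mathfrak{so}(H^2)$.
Let $\varphi\colon H^{4n-2}\to H^2$ be its component; it is given by $\kappa_2(\E)$.
Then $\varphi\circ\mathsf b$ is a Hodge similitude.
By \eqref{eqn: generic} it is a rational scalar on $N^\perp$.
So $\varphi\circ\mathsf b=\lambda\psi$, where $\lambda\in\Q^\times$ and $\psi\in{\rm O}(\Lambda_\Q)$ preserves the positive cone of $X$ and is $\pm1$ on $N^\perp$.
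The class $\kappa(\E)$ is killed by the pairs $(x,\psi x\psi^{-1})$, $x\in\mathfrak{so}(H^2)$.

\begin{lemma}\label{lem: psi}
We have $\psi(H)=\epsilon\,(c'/c)L$, where $\epsilon>0$ does not depend on $c,c'$.
\end{lemma}

\begin{proof}
A fixed multiple of $\mathsf b(H)$ is the class of a complete intersection curve in $A$.
Let $\zeta$ be the $K$-theory class of this curve, corrected by a rational multiple of a point so that $\Phi\zeta$ has rank zero on $A$.
Then $\varphi$ sends the curve to $c_1(\Phi'\Phi\zeta)$.
On $A\times A$ we have ${\rm ch}(K)=\rk(K)e^{-\delta^*L/c}$.
So $c_1(\Phi\zeta)\in H^2(A)$ is $\rk(K)c^{-2}$ times a fixed class.
By \eqref{eqn: c1}, $\lambda\psi(H)$ is a fixed multiple of $\rk(K)\rk(K')c^{-2}L$.
By transposition, $\lambda\psi^{-1}(L)$ is a fixed multiple of $\rk(K)\rk(K')c'^{-2}H$.
Dividing the two relations gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: isometry}]
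By the two lemmas, $\E$ is slope-stable for $(\omega,\psi\omega)$, where $\omega$ runs over an open cone of K\"ahler classes.
The class $\kappa_2(\E)$ stays of Hodge type along the diagonal twistor lines.
By Verbitsky's theorem \cite{Ve}, in the form of \cite[\S5]{Ma2}, $\proj(\E)$ deforms along every chain of such lines whose vertices have Picard number zero.
At these vertices the K\"ahler cone is the positive cone, so the first factor can be made to reach any $X_1\in\mathfrak M$.
The second factor $X_1'$ then has period $\psi({\rm per}\,X_1)$.

If $X_1$ is projective, so is $X_1'$, and the deformed projective bundle is algebraic.
Hence $\psi\circ\mathsf b^{-1}$ and its transpose $\psi^{-1}\circ\mathsf b^{-1}$ are algebraic.
The map $\mathsf b$ is always algebraic.
Indeed, by Fujiki's relation it is a linear combination of $x\mapsto xh^{2n-2}$ and $x\mapsto(\int xh^{2n-1})h^{2n-1}$, for $h$ ample.
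So $\psi$, $\psi^{-1}$ and $\mathsf b^{-1}$ are algebraic.

Let $\Gamma'$ be the set of $\gamma\in{\rm O}(\Lambda_\Q)$ such that $\gamma$ and $\gamma^{-1}$ are algebraic for all projective pairs whose periods they match.
By (S1) it is a group containing ${\rm Mon}$, and it contains every $\psi$.
Compare the isometries $\psi$ for $(c,c')$ and $(mc,c')$, and take the square of their quotient.
By Lemma \ref{lem: psi}, for every $m\geq1$ the group $\Gamma'$ contains the element
\begin{equation*}
H\mapsto m^2H,\qquad L\mapsto m^{-2}L,\qquad{\rm id}\text{ on }N^\perp.
\end{equation*}
Conjugating the Eichler transvections in ${\rm Mon}$ by these elements gives all rational transvections along $H$ and $L$.
Hence $\Gamma\subset\Gamma'$.
\end{proof}

\section{Polygons of rational curves}\label{sec: polygon}

In this section we construct the higher Chow cycles.
It does not depend on \S\ref{sec: FM}--\S\ref{sec: isometry}.
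For $h\in\Lambda_\Q$ of positive square, let $\mathcal D_h$ be the component of the period domain of $h^\perp$ on which $h$ lies in the positive cone.

\begin{theorem}\label{thm: polygon}
Let $h=L+\lambda H$ with $\lambda\in\Q$ sufficiently large.
Over a nonempty open subset of $\mathcal D_h$ there is a family of $(2n,1)$-cycles $\xi_t$ such that the restriction of $r(\xi_t)$ to $H^{1,1}_\R\cap h^\perp$ is continuous in $t$ and nowhere zero.
\end{theorem}

\subsection{A uniruled divisor}

A vertical prime divisor for $f$ has its class in $H^\perp\cap N_\Q=\Q H$, so it is the full preimage of its image.
By (S3), the general singular fibers of $f$ are therefore reduced, and likewise for $f'$.
By \cite{HO} the discriminant is a nonempty divisor.
Moreover, the normalization of each component of a reduced general singular fiber is a $\proj^1$-bundle over an abelian variety of dimension $n-1$.

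For $b_2\geq7$, a stronger form of the next lemma is due to Varvak \cite{Va}.

\begin{lemma}\label{lem: simple}
A very general fiber of $f$ is a simple abelian variety.
\end{lemma}

\begin{proof}
Let $\mathbb V=R^1f_*\C$ on the smooth locus $B^\circ$.
Its monodromy group is generated by the local monodromies $T$ around the discriminant.
Over a transverse disc there is a section, and the special fiber of the N\'eron model has abelian part of dimension $n-1$.
So $\rk(T-1)\leq2$.

No $T$ has order two.
Otherwise the family over the disc would be bimeromorphic to the quotient of an abelian scheme by an involution, with transversal $A_1$-singularities.
The crepant resolution has a fiber component of multiplicity two.
It is isomorphic in codimension one to our family, which has reduced fibers; this is a contradiction.
Note also that $\wedge^2\mathbb V$ has a one-dimensional space of invariants, by (S4).

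Suppose that $f$ is isotrivial.
Then $\mathbb V^{1,0}$ is an irreducible local system, generated by complex reflections of order $>2$.
It is not isomorphic to $\mathbb V^{0,1}$, so the splitting of $\mathbb V$ is defined over $\bar\Q$.
The Leray map $N^\perp_\C\to H^1(B^\circ,\mathbb V)$ is injective and sends $\sigma$ into $H^1(\mathbb V^{1,0})$.
By \eqref{eqn: generic} it sends $\bar\sigma$ there too, which is absurd.

By \cite{Ba}, the period map of $f$ is then generically immersive.
Decompose the geometric generic fiber, up to isogeny, into orthogonal simple factors $J_i$.
Locally this splits $T_B=\bigoplus T_i$.
The derivative of the period map is a symmetric cubic form, so the period of $J_i$ is constant along $T_j$ for $j\neq i$.
It is thus immersive along $T_i$, and the $J_i$ are pairwise non-isogenous.
The monodromy permutes them transitively.
If there were several, some $T$ would move one of them.
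The bound $\rk(T-1)\leq2$ then forces $T$ to exchange two elliptic curves and to have order two, a contradiction.
\end{proof}

Let $D$ be a prime divisor over the discriminant of $f'$.
It is swept out by a family $S\times\proj^1\to D$ of rational curves, which we call \textit{rulings}, with $\dim S=2n-2$.
Their class is a positive multiple of $\mathsf b(L)$.

Rational curves sweeping out $D$ are tangent to the kernel of $\sigma|_D$, and $X$ is not uniruled.
So every small deformation of a general ruling in $X$ is a ruling.
Let $T=S\times\proj^1\times\proj^1$ be the space of rulings with two marked points $x,y$.

\begin{lemma}\label{lem: dominant}
The map $S\times\proj^1\dashrightarrow\proj(T_B)$, given by the tangent directions of the images of the rulings under $f$, is dominant.
So is the map $(f(x),f(y))\colon T\to B\times B$.
\end{lemma}

\begin{proof}
Let $b$ be very general and $x\in D\cap X_b$ general.
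The form $\sigma$ identifies $T_bB$ with $T_x^*X_b$.
Under this identification the direction of the ruling at $x$ becomes the conormal direction of $D\cap X_b$.
By Lemma \ref{lem: simple} the components of this divisor are ample, so their Gauss maps are dominant.
This proves the first assertion.
Curves through $b$ with general tangent directions cannot all lie in one hypersurface, which gives the second.
\end{proof}

\subsection{Rigid polygons}

The two fibrations, the rulings and Lemma \ref{lem: dominant} persist on a Zariski open subset of the family of $X$.
In this subset choose $X_0$ with ${\rm NS}(X_0)_\Q=N_\Q\oplus\Q\tau$, where $\tau\in N^\perp$ is primitive of very negative square.
Such members are dense.

By (S2), no wall of $X_0$ is orthogonal to $H$.
By integrality, the ample cone then contains a horoball $\{(\omega,H)^2<\epsilon(\omega,\omega)\}$.
The transvection along $H$ defined by a suitable multiple of $\tau$ lies in ${\rm Mon}$ and preserves this horoball.
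By (S1) it comes from an automorphism $g$.

We use the theorem of Amerik and Cantat on parabolic automorphisms \cite{AC}.
It says that a power of $g$ acts on the smooth fibers of $f$ by translations, and that the Betti map of the translation vector has generically maximal rank.
Let $\theta_b\colon T_bB\to{\rm Lie}(X_b)$ be the differential of the Betti map.
The points $b$ where the translation is torsion are dense.
If $g^k$ fixes $X_b$ pointwise, then along $X_b$
\begin{equation*}
dg^k=1+k\,\theta_b\circ df.
\end{equation*}
As $g$ is symplectic, $\theta_b$ is a symmetric bilinear form on $T_bB$ via $\sigma$.

By Lemma \ref{lem: dominant}, we can choose a general ruling $\ell$ and smooth points $x,y\in\ell$, lying over $b$ and $b'$, with the following properties.
\begin{itemize}
\item[(i)] $T\to B\times B$ is \'etale at $(\ell,x,y)$.
\item[(ii)] $\theta_b$ and $\theta_{b'}$ are nondegenerate, and the tangent directions of $f(\ell)$ at $b$ and $b'$ are not isotropic.
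\item[(iii)] The translation is torsion at $b$ and $b'$.
\end{itemize}
Indeed, (i) and (ii) hold on a dense open subset of $T$, and (iii) on a dense subset.
Replace $g$ by a large power which fixes $X_b$ and $X_{b'}$ pointwise.

Let $j_1,\dots,j_s$ be a concatenation of pairs $(j,-j)$ with $j\geq1$, where $j$ may vary from pair to pair.
Put $\ell_i=g^{j_i}\ell$.
Glue the normalizations of $\ell_i$ and $\ell_{i+1}$ at $x$ for odd $i$, and at $y$ for even $i<s$.
Mark the points over $y$ on $\ell_1$ and $\ell_s$.
This gives a two-pointed stable map $\Pi$ of genus zero whose marked points have the same image.

By (ii), $\sigma$ pairs the two branches at each node nontrivially.
We call such a node \textit{symplectic}.

\begin{lemma}\label{lem: node}
A symplectic node is not smoothed in any deformation of a genus zero stable map inside $X_0$.
\end{lemma}

\begin{proof}
Suppose that it is smoothed over a disc, with local equation $\xi\xi'=t^e$.
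The pullback of $\sigma$ to the total space vanishes, since this is a family of rational curves.
So the integral of a local primitive of $\sigma$ over the vanishing cycle is constant, hence zero.

In Darboux coordinates, write the map as $u_0+\sum_{k>0}(u_k\xi^k+u_k'\xi'^k)$, with coefficients holomorphic in $t$.
The integral is a nonzero constant times $\sum_{k>0}k\,t^{ek}\sigma(u_k,u'_k)$.
Hence $\sigma(u_1,u_1')=0$ at $t=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem: rigid}
The point $\Pi$ is isolated in the locus ${\rm ev}_1={\rm ev}_2$ of $\overline M_{0,2}(X_0)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: node}, a nearby point of this locus is a closed polygon whose $i$-th side is the image under $g^{j_i}$ of a ruling.
Let $z_i\in B$, $i\in\Z/s$, be the images of its vertices.
By (i) they determine the polygon.
Write $(x(z,z'),y(z,z'))$ for the local inverse of $T\to B\times B$.
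For odd $i$ the vertex condition is
\begin{equation*}
g^{j_i}x(z_i,z_{i-1})=g^{j_{i+1}}x(z_i,z_{i+1}).
\end{equation*}
Its linearization is
\begin{equation*}
(j_i-j_{i+1})\,\theta_b(\dot z_i)=\partial_2x\,(\dot z_{i+1}-\dot z_{i-1}).
\end{equation*}
For even $i$ there is a similar equation with $\theta_{b'}$ and $\partial_1y$.

Passing to a power of $g$ scales $\theta$.
So we may assume that $\theta_b^{-1}\partial_2x$ and $\theta_{b'}^{-1}\partial_1y$ have norm $<1/2$, independently of the sequence $(j_i)$.
Since $j_i\neq j_{i+1}$, the equation for the largest $\dot z_i$ shows that all $\dot z_i$ vanish.
\end{proof}

\subsection{Proof of Theorem \ref{thm: polygon}}

We have $g^j_*L=L+jv+j^2\lambda_0H$, with $0\ne v\in\Q\tau$ and $\lambda_0>0$.
The mean of the $j_i^2$ can be any rational number $\geq1$.
So for rational $\lambda\geq\lambda_0$ we can choose $\Pi$ with class proportional to $\mathsf b(h)$.

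Let ${\rm Def}$ be the Kuranishi space of $X_0$, and ${\rm Def}_h$ the divisor where $h$ stays of type $(1,1)$.
We use Ran's dimension count, as in \cite{CMP}.
The relative space of two-pointed stable maps lies over ${\rm Def}_h$.
Each of its components has dimension at least
\begin{equation*}
2n-1+\dim{\rm Def}=2n+\dim{\rm Def}_h.
\end{equation*}
The condition ${\rm ev}_1={\rm ev}_2$ consists of $2n$ equations.
By Lemma \ref{lem: rigid}, this locus has a component through $\Pi$ which is finite and surjective over the germ ${\rm Def}_h$.

Restrict to the dense open part where this cover is \'etale and the domain curves are equisingular.
On each component $C$ of the path joining the marked points, take a function $\phi_C$ of degree one.
We put its zero at the point where the path enters $C$, and its pole where the path leaves.
The pushforward of $\sum(C,\phi_C)$ is a $(2n,1)$-cycle $\xi_t$.

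The class of each $C$ is of Hodge type on an open subset of $\mathcal D_h$, so it is a multiple of $\mathsf b(h)$.
Hence the functional \eqref{eqn: regulator} on $h^\perp$ does not depend on the scaling of the $\phi_C$, and it is continuous in $t$.
It remains to show that it is not identically zero.

Approach $\Pi$ along a disc with coordinate $t$.
Extend $\eta_0=-v$ to a smooth family $\eta_t$ of closed real $(1,1)$-forms orthogonal to $h$.
The number $I_i=\int_{\ell_1+\dots+\ell_i}\eta_0$ is a fixed positive multiple of $j_1+\dots+j_i$.
So it is positive for odd $i$ and zero for even $i$.
If the $i$-th node is not smoothed, then $I_i=0$.
Thus all odd nodes are smoothed.

At a smoothed node, with equation $\xi\xi'=t^{e_i}$, the orders of $\phi_C$ along $\ell_i$ and $\ell_{i+1}$ satisfy $m_i-m_{i+1}=e_i$.
The function $\log|\phi_C|/\log|t|$ tends to $m_i$ away from the special points of $\ell_i$.
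It is bounded on the necks, whose area can be made arbitrarily small.
Therefore
\begin{equation*}
\lim_{t\to0}\frac{r(\xi_t)(\eta_t)}{\log|t|}=\sum_im_i\int_{\ell_i}\eta_0=\sum_{i\ {\rm odd}}e_iI_i>0.
\end{equation*}
So the regulator is nonzero on a nonempty open set. \qed

\section{Proof of Theorem \ref{thm: main}}\label{sec: proof}

For a projective period point $z$, let $\mathcal R(z)\subset H^{1,1}_z(\R)$ be the image of the real regulator on $(2,1)$-cycles.
By Theorem \ref{thm: isometry}, it does not depend on the manifold in $\mathfrak M$ with period $z$.
By the same theorem, $\mathsf b(\mathcal R(z))$ is the image of the regulator on $(2n,1)$-cycles, and
\begin{equation}\label{eqn: equivariance}
\mathcal R(\gamma z)=\gamma\mathcal R(z),\qquad\gamma\in\Gamma.
\end{equation}

Let $z$ be the period of the manifold in Theorem \ref{thm: main}, and $h$ an ample class.
The squares of the vectors $L+\lambda H$, with $\lambda$ large, meet every positive square class of $\Q$.
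After applying an element of $\Gamma$ and rescaling, we may therefore assume that $h$ is as in Theorem \ref{thm: polygon} and that $z\in\mathcal D_h$.

Decomposable cycles give $h\in\mathcal R(t)$ for all $t\in\mathcal D_h$.
So Theorem \ref{thm: polygon} gives an open set $O\subset\mathcal D_h$ and a continuous, nowhere zero section
\begin{equation*}
s(t)\in\mathcal R(t)\cap h^\perp,\qquad t\in O.
\end{equation*}

The group $G={\rm SO}^0(h^\perp_\R)$ is transitive on $\mathcal D_h$, and $\Gamma\cap G$ is dense in $G$ by real approximation.
By \eqref{eqn: equivariance},
\begin{equation*}
\gamma^{-1}s(\gamma z)\in\mathcal R(z)
\end{equation*}
for all $\gamma\in\Gamma\cap G$ with $\gamma z\in O$.
Since $\mathcal R(z)$ is closed, the same holds for all $\gamma\in G$ with $\gamma z\in O$.
These vectors are nonzero, and they form a set invariant under the stabilizer of $z$.
This stabilizer is ${\rm SO}(2)\times{\rm SO}(b_2-3)$, and it is transitive on the directions in $H^{1,1}_z(\R)\cap h^\perp$.
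Hence $\mathcal R(z)=H_z^{1,1}(\R)$, which proves (1).

For (2), intersect the $(2,1)$-cycles with $h^{p-2}$.
By hard Lefschetz, $h^{p-2}\colon H^2\to H^{2p-2}$ is an injective morphism of Hodge structures.
So the regulators of these cycles span a space of dimension $b_2-2-\rho$ modulo the real span of the Hodge classes.
The regulators of decomposable cycles lie in that span.
This proves (2). \qed

\end{document}
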